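\documentclass[11pt, leqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lgt}{length}

\title{The dimension of Newton strata at Iwahori level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the dimension of every Newton stratum of the Siegel modular variety with Iwahori level structure, and of unitary Shimura varieties with Iwahori level at a split prime. Equivalently, we give a closed formula for the dimension of the union $X(\mu,b)$ of affine Deligne--Lusztig varieties over the admissible set, for ${\rm GL}_n$ and ${\rm GSp}_{2g}$, minuscule $\mu$ and arbitrary $b$. The excess over the dimension at hyperspecial level depends only on an approximation of the Newton polygon by slopes $1/h$ and $1-1/h$.
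\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $G$ be a split reductive group over a local field and let $\mu$ be a dominant cocharacter. The admissible set $\Adm(\mu)$ indexes the strata in the special fiber of a local model with Iwahori level. For a $\sigma$-conjugacy class $b$, the union of affine Deligne--Lusztig varieties
$$X(\mu,b)=\bigcup_{w\in \Adm(\mu)}X_w(b)$$
is the group-theoretic model of a Rapoport--Zink space with Iwahori level, and it governs the Newton stratum of $b$ in a Shimura variety \cite{Ra}. Two basic questions about these objects have been answered. Admissibility can be tested one vertex at a time, by Kottwitz--Rapoport \cite{KR} in the cases treated here and by Haines--He \cite{HH} in general. Moreover $X(\mu,b)$ is nonempty exactly when $b\in B(G,\mu)$, by He \cite{He2}. The next question is its dimension.

At hyperspecial level the answer is
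$$\dim X_\mu(b)=\langle\rho,\mu-\nu_b\rangle-\tfrac12\dft(b),$$
where $\nu_b$ is the Newton point and $\dft(b)$ is the defect \cite{GHKR,Vi1}. At Iwahori level, He and Yu \cite{HY} found a formula for sufficiently regular $\mu$, and Sadhukhan \cite{Sa} studied the maximal class $b$. Regularity excludes the cocharacters of Shimura varieties in higher rank. For the Siegel variety of genus $g$, G\"ortz and Yu \cite{GY} showed that the supersingular locus has dimension $g^2/2$ for even $g$, and dimension between $g(g-1)/2$ and $(g^2-1)/2$ for odd $g$. They also computed the dimension of the $p$-rank zero locus, and Hamacher \cite{Ha1} showed that the locus of $p$-rank $f$ has dimension $\lfloor (g^2+f)/2\rfloor$. To our knowledge no formula for a general Newton stratum has been proposed.

In this article we determine $\dim X(\mu,b)$ for all $b\in B(G,\mu)$ in the following two cases:
\begin{itemize}
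\item the \emph{linear case}: $G={\rm GL}_n$ and $\mu=(1^{(d)},0^{(n-d)})$;
\item the \emph{symplectic case}: $G={\rm GSp}_{2g}$ and $\mu=(1^{(g)},0^{(g)})$.
\end{itemize}

\subsection{The notion of elementary hull}
We regard $b$ as an isocrystal with slopes in $[0,1]$. Let $E_\lambda$ be the simple isocrystal of slope $\lambda$.

\begin{defn}
The \emph{elementary hull} $b^+$ is obtained from $b$ as follows. Let $E_{d/n}$ be a simple summand of rank $n$ with $0<d/n\le 1/2$. Write $n=h_1+\dots+h_d$ with integers $h_i$ which differ by at most one, and replace the summand by $\bigoplus_i E_{1/h_i}$. In the same way replace a summand $E_{1-d/n}$ by $\bigoplus_i E_{1-1/h_i}$. Keep the summands of slope $0$ and $1$.
\end{defn}

Thus $b\le b^+$ in $B(G,\mu)$. For example, $E_{2/5}^+=E_{1/3}\oplus E_{1/2}$. Put
$$\Delta(b)=\langle\rho,\nu_{b^+}-\nu_b\rangle-\tfrac12\big(\dft(b)-\dft(b^+)\big)=\dim X_\mu(b)-\dim X_\mu(b^+).$$

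\subsection{Statement of main theorem}
In the linear case, let $h_1,\dots,h_c$ be the ranks of the simple summands of $b^+$ of slope different from $0$ and $1$, and put
$$D(b)=\sum_{i<j}\min(h_i,h_j).$$
In the symplectic case, write the part of $b^+$ with slopes different from $0$ and $1$ as
\begin{equation}\label{shape}
\bigoplus_{i=1}^c\big(E_{1/h_i}\oplus E_{1-1/h_i}\big)\oplus E_{1/2}^{\,\epsilon},\qquad h_i\ge2,\quad \epsilon\in\{0,1\},
\end{equation}
and put
$$D(b)=2\sum_{i<j}\min(h_i,h_j)+\sum_i\big(\lfloor h_i/2\rfloor+1\big)+\epsilon\sum_i\min(h_i-1,2).$$

\begin{theorem}\label{main}
In the linear and the symplectic case, for every $b\in B(G,\mu)$,
$$\dim X(\mu,b)=D(b)+\Delta(b).$$
In particular, $\dim X(\mu,b)-\dim X_\mu(b)$ depends only on $b^+$.
\end{theorem}

\subsection{Outline of proof}
By the vertexwise description of $\Adm(\mu)$, the points of $X(\mu,b)$ are complete chains of lattices stable under $F$ and $V$. The proof has four steps.

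\begin{itemize}
\item We split off the extreme slopes, and bound the dimension of the extensions of two chains by the number of \emph{links} between them. See Propositions \ref{fiber} and \ref{oddfiber}.

\noindent Fibering over the graded pieces of a chain is the method of \cite{GHKR}. At Iwahori level the dimension of the fibers varies, and this is the main difficulty.
\item We reduce to partial chains in which every nontrivial link passes over a prescribed vertex. See Proposition \ref{key}.

\noindent This is the key step. It is a convexity argument with two opposite modifications of a chain. The modifications resemble the Hecke correspondences of \cite{Na}.
\item We count the links of such chains by decomposing a directed graph into simple cycles. See Proposition \ref{count}. This gives the upper bound.
\item We construct admissible elements with generic class $b^+$, and pass from $b^+$ to $b$ by purity. See \S\S\ref{lower}--\ref{lowersp}. This gives the lower bound.

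\noindent The use of purity for such bounds goes back to \cite{dJO}; we follow \cite{Vi2,MV}.
\end{itemize}

\subsection{Applications of main theorem}
Let $\mathcal A_I$ be the special fiber of the Siegel modular variety of genus $g$ with Iwahori level at $p$, and let $\mathcal A_I^b$ be the Newton stratum of $b$. Every maximal chain from $b$ to $b^+$ in $B(G,\mu)$ has length
\begin{equation}\label{length}
\lgt[b,b^+]=\langle\rho,\nu_{b^+}-\nu_b\rangle+\tfrac12\big(\dft(b)-\dft(b^+)\big);
\end{equation}
see \cite{Ch} and \cite[\S3.2]{MV}. In the notation of \eqref{shape}, put
$$s(b)=\#\{i\mid h_i\text{ is odd}\}+\epsilon\big(2\,\#\{i\mid h_i=2\}+1\big).$$

\begin{theorem}\label{siegel}
If $b$ has $p$-rank $f$, then
$$\dim\mathcal A_I^b=\frac{g^2+f-s(b)}2-\lgt[b,b^+].$$
\end{theorem}

For example, for $g=5$ there are five Newton polygons of $p$-rank zero. Their smallest slopes are $1/5$, $1/4$, $1/3$, $2/5$, $1/2$. The strata have dimensions $10,9,8,7,6$ at hyperspecial level, and $12,12,12,11,10$ at Iwahori level. For even $g$, the Newton strata of $p$-rank zero which have the largest possible dimension $g^2/2$ correspond to the partitions of $g/2$. Taking the maximum over all $b$ of given $p$-rank recovers Hamacher's formula.

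Now consider a PEL Shimura variety for a unitary group of signature $(d,n-d)$ attached to an imaginary quadratic field, with $G_{\mathbb Q_p}={\rm GL}_n\times\mathbb G_m$ and Iwahori level at $p$. Let $n_0$ be the rank of the part of $b$ with slopes different from $0$ and $1$. For $r\geq 2$, let $a_r$ (resp.\ $a'_r$) be the number of simple summands of $b^+$ of rank $>r$ and slope $<1/2$ (resp.\ $>1/2$).

\begin{theorem}\label{unitary}
The Newton stratum of $b$ has codimension
$$\frac{n_0}2+\frac12\sum_{r\ge2}(a_r-a'_r)^2+\lgt[b,b^+]$$
in the special fiber.
\end{theorem}

\section{Notation}

\subsection{}
The dimension of $X_w(b)$ is determined by the class polynomials of the extended affine Weyl group, so it does not depend on the local field; see \cite[Thm.~6.1]{He1} and \cite[Rem.~1.3]{MV}. We therefore take $k=\overline{\mathbb F}_q$ with $q$ odd, $L=k((t))$ and $\cO=k[[t]]$, with Frobenius $\sigma$.

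An isocrystal is a finite-dimensional $L$-vector space $N$ with a $\sigma$-linear bijection $F$. We put $V=tF^{-1}$. The slopes $\lambda_1\le\dots\le\lambda_n$ always lie in $[0,1]$, and $\deg N$ is their sum. The dual $N^\vee$ is normalized by $\langle Fv,w\rangle=\sigma\langle v,Vw\rangle$, so it has slopes $1-\lambda_i$. A \emph{symplectic} isocrystal has a nondegenerate alternating form satisfying the same identity.

For ${\rm GL}_n$ the defect is the rank minus the number of simple summands. We put
$$\delta(N)=\sum_{i<j}\min(\lambda_i,\lambda_j)-\tfrac12\dft(N).$$
Since $\langle2\rho,\nu\rangle=(n-1)\deg N-2\sum_{i<j}\min(\lambda_i,\lambda_j)$, we have
\begin{equation}\label{delta}
\delta(N)=\delta(N^+)+\Delta(N),\qquad \delta\Big(\bigoplus_iE_{1/h_i}\Big)=\sum_{i<j}\min(h_i,h_j).
\end{equation}
For ${\rm GSp}_{2g}$ the defect is $g$ minus the number of simple summands of a maximal isotropic subisocrystal, and
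\begin{equation}\label{rhosp}
\langle2\rho,\nu\rangle=\frac{g(g+1)}2-2\sum_{i\le j\le g}\min(\lambda_i,\lambda_j).
\end{equation}

\subsection{}
A \emph{chain of period $m$} is a family of lattices $(\Lambda_j)_{j\in\ZZ}$ with $\Lambda_j\supset\Lambda_{j+1}$ and $\Lambda_{j+m}=t\Lambda_j$. Repetitions are allowed. We call the integers \emph{vertices} and the elements of $\ZZ+\frac12$ \emph{positions}. For a position $\theta$ put
$$\Lambda_{\ge\theta}=\Lambda_{\theta-1/2},\qquad\Lambda_{>\theta}=\Lambda_{\theta+1/2},\qquad n_\theta(\Lambda)=\dim_k\Lambda_{\ge\theta}/\Lambda_{>\theta}.$$
A vector $v\in\Lambda_{\ge\theta}\setminus\Lambda_{>\theta}$ has \emph{position} $\alpha(v)=\theta$. The chain is \emph{complete} if all $n_\theta\le1$. A basis $(e_i)$ is \emph{adapted} to $\Lambda$ if each $\Lambda_j$ is spanned over $\cO$ by multiples of the $e_i$. Any two chains have a common adapted basis.

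The dual chain is $\Lambda^\vee_{-j}=\{w\mid\langle \Lambda_j,w\rangle\subset t\cO\}$. Dual adapted bases then have opposite positions. A semilinear map $A$ between spaces with chains $\Lambda,\Lambda'$ \emph{preserves} the chains if $A\Lambda_j\subset\Lambda'_j$ for all $j$. It \emph{raises} them if $A\Lambda_j\subset\Lambda'_{j+1}$ for all $j$. A chain in an isocrystal is \emph{strict} if $F$ raises it. If all slopes are positive, every complete $F$-stable chain is strict.

\subsection{}
Let $N$ be the isocrystal of $b$. Let $\cX(N)$ be the space of complete chains of period $\rk N$ which are stable under $F$ and $V$. In the symplectic case we also require $\Lambda^\vee=\Lambda$.

By \cite[Thms.~3.5 and 4.5]{KR}, the relative position of $\Lambda$ and $F\Lambda$ is admissible if and only if $t\Lambda_j\subset F\Lambda_j\subset\Lambda_j$ for all $j$. So $X(\mu,b)=\cX(N)$ in the linear case. In the symplectic case $X(\mu,b)$ is the disjoint union of the images of $\cX(N)$ under the powers of $F$. In both cases $\dim X(\mu,b)=\dim\cX(N)$.

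A \emph{family} of chains means a constructible subset of finite type of an affine flag variety. Any family is a finite union of families on which the discrete invariants below are constant.

\subsection{}
Let $\Lambda$ be an $F$-stable chain in an isocrystal $P$ of rank $n$. Choose a basis $e_1,\dots,e_n$ adapted to $\Lambda$ and to $F^{-1}\Lambda$, and define $e_i$ for all $i\in\ZZ$ by $e_{i+n}=te_i$. Put
$$\theta_i=\alpha(e_i),\qquad\theta'_i=\alpha(Fe_i)\ge\theta_i.$$
The interval from $\theta_i$ to $\theta'_i$ is the \emph{arc} $i$. It \emph{crosses} the vertex $j$ if $\theta_i<j<\theta'_i$. The arcs record the relative position of $\Lambda$ and $F\Lambda$. They have the following properties.
\begin{itemize}
\item[(A1)] Exactly $n_\theta(\Lambda)$ arcs start at $\theta$, and the same number end there.
\item[(A2)] Each vertex $j$ is crossed by exactly $\dim F^{-1}\Lambda_j/\Lambda_j=\deg P$ arcs.
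\item[(A3)] If $\Lambda_j$ is $V$-stable, then no arc crosses both $j$ and $j+m$.
\end{itemize}
The last one holds because $V$-stability means $F^{-1}\Lambda_{j+m}\subset\Lambda_j$.

\subsection{}
Let $\Lambda'$ be an $F$-stable chain of the same period in an isocrystal $P'$ of rank $n'$, with basis $e'_j$ and arcs from $\varphi_j$ to $\varphi'_j$.

\begin{defn}
A \emph{link} is a pair $(i,j)$, taken modulo $(i,j)\sim(i+n,j-n')$, such that
$$\theta_i+\varphi_j\le0,\qquad\theta'_i+\varphi_j>0,\qquad\theta_i+\varphi'_j>0.$$
Its \emph{span} is the interval $[\theta_i,-\varphi_j]$, which lies in the arc $i$. The link is \emph{trivial} if its span is a point. The number of links is denoted $\lk(\Lambda,\Lambda')$.
\end{defn}

Suppose that $\Lambda'=\Lambda$ and $m$ is even. The involution $(i,j)\mapsto(j,i)$ acts on links and reflects their spans. Let $\lk^+(\Lambda)$ be its number of orbits. A fixed link has the form $(i,i+rn)$, and its span is centered at the vertex $-rm/2$. We call it \emph{odd} if $r$ is odd. Let $\lk^-(\Lambda)$ be $\lk^+(\Lambda)$ minus the number of odd fixed links.

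Finally, let $\kappa(\Lambda)$ be the number of arcs which start in $(0,m/2)$ plus the number of arcs which cross both $0$ and $m/2$. It equals
$$\dim\Lambda_0/\Lambda_{m/2}+\dim F^{-1}\Lambda_{m/2}/(\Lambda_0\cap F^{-1}\Lambda_{m/2}),$$
so it depends only on $\Lambda_0$ and $\Lambda_{m/2}$.

\subsection{}
Give $Q=P'^\vee$ the chain dual to $\Lambda'$. Let $(e^*_j)_{j\in\ZZ}$ be dual to $(e'_j)_{j\in\ZZ}$ for the constant term of the pairing. A linear map $B:Q\to P$ has a matrix $B_{ij}\in k$, defined by $Be^*_j=\sum_iB_{ij}e_i$, and $B_{i+n,j-n'}=B_{ij}$.

\begin{lemma}\label{matrix}
The map $B$ \textup{(}resp.\ $FB$, resp.\ $BV$\textup{)} preserves the chains if and only if $B_{ij}=0$ whenever $\theta_i+\varphi_j<0$ \textup{(}resp.\ $\theta'_i+\varphi_j<0$, resp.\ $\theta_i+\varphi'_j<0$\textup{)}. The criterion for raising the chains is the same with $\le$ in place of $<$.
\end{lemma}

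\begin{proof}
The vectors $e_i$, $Fe_i$, $e_j^*$ and $V^{-1}e_j^*$ give adapted bases, with positions $\theta_i$, $\theta'_i$, $-\varphi_j$ and $-\varphi'_j$.
\end{proof}

\section{On extensions of chains}

\subsection{Contraction}\label{contr}
Let $N=P\oplus N_0\oplus Q$ be a decomposition into subisocrystals, and put $P'=Q^\vee$. In the symplectic case we assume that $P$ and $Q$ are isotropic and that $N_0=(P\oplus Q)^\perp$, so that $P'=P$.

A chain in $\cX(N)$ induces complete chains, stable under $F$ and $V$, on the graded pieces of $P\subset P\oplus N_0\subset N$. Fix three such chains, and let $\Lambda^0$ be their direct sum. Write $\Lambda$ for the chain in $P$ and $\Lambda'$ for the dual of the chain in $Q$. In the symplectic case $\Lambda'=\Lambda$. Since $\Lambda^0$ is complete, the three chains have no positions in common.

Let $Z\subset\cX(N)$ be the set of chains with these graded pieces. It lies in the orbit $U(L)\Lambda^0$, where $U$ is the unipotent radical of the stabilizer of the filtration in $G$. We write $u\in U(L)$ as $1+\eta+\eta'+B$, with $\eta:N_0\to P$, $\eta':Q\to N_0$ and $B:Q\to P$.

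\begin{lemma}\label{contraction}
Let $Z_0$ be the set of chains $u\Lambda^0$ for which the maps
$$F\eta,\qquad FB,\qquad\eta V,\qquad\eta'V,\qquad(B-\eta\eta')V$$
preserve the chains. Then $\dim Z\le\dim Z_0$.
\end{lemma}

\begin{proof}
Let $z\in\mathbb G_m$ act on $P,N_0,Q$ by $z^q,1,z^{-q}$. In root coordinates, $U(L)\Lambda^0$ is an increasing union of affine spaces on which this action is linear with positive weights. Let $Z'$ be an irreducible subvariety of $Z$. Take the closure of $\{(z\cdot x,z)\mid x\in Z',\ z\neq 0\}$ over the affine line. Its fiber at $z=0$ contains $\Lambda^0$, and hence has dimension $\dim Z'$.

Write $F_P,F_0,F_Q$ for the components of $F$, extended by zero, and similarly for $V$. Conjugating $F$ and $V$ by $z$ and rescaling, we see that $z\cdot x$ is stable under
$$F_P+z^{q(q-1)}F_0+z^{2q(q-1)}F_Q\qquad\text{and}\qquad V_Q+z^{q-1}V_0+z^{2(q-1)}V_P.$$
The chain it induces on $P\oplus N_0$ is stable under $V_0+z^{q-1}V_P$. These are closed conditions on the orbit. So a chain $u\Lambda^0$ in the fiber at $z=0$ is stable under $F_P$ and $V_Q$, and it induces a $V_0$-stable chain on $P\oplus N_0$. Conjugating these three operators by $u$ gives the stated conditions.
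\end{proof}

\begin{prop}\label{fiber}
In the linear case
$$\dim Z\le\rk N_0\cdot(\deg P+\deg P')+\lk(\Lambda,\Lambda').$$
In the symplectic case
$$\dim Z\le\rk N_0\cdot\deg P+\lk^+(\Lambda).$$
\end{prop}

\begin{proof}
Send a point of $Z_0$ to the classes of $\eta$ and $\eta'$ modulo maps which preserve the chains. By (A2), the condition on $F\eta$ confines the class of $\eta$ to a space of dimension $\rk N_0\cdot\deg P$. Dually, the class of $\eta'$ lies in a space of dimension $\rk N_0\cdot\deg P'$. In the symplectic case $\eta$ determines $\eta'$.

Two points of one fiber have representatives with the same $\eta$ and $\eta'$. Let $C$ be the difference of their components $B$. Then $FC$ and $CV$ preserve the chains, and $C$ is symmetric in the symplectic case. None of the sums in Lemma \ref{matrix} is zero, because $P$ and $Q$ have no common positions. So, modulo maps which preserve the chains, $C$ is supported on links. The fibers therefore have dimension at most $\lk(\Lambda,\Lambda')$, resp.\ $\lk^+(\Lambda)$.
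\end{proof}

\subsection{The anisotropic summand}
When $N_0=E_{1/2}$, the symplectic bound must be improved. The \emph{shift} of a chain is the chain obtained by adding $m/2$ to all positions.

\begin{prop}\label{oddfiber}
In the symplectic case suppose that $N_0=E_{1/2}$. Then, after possibly replacing $\Lambda$ by its shift,
$$\dim Z\le\deg P+\kappa(\Lambda)+\lk^-(\Lambda).$$
\end{prop}

\begin{proof}
The chain in $N_0$ has an adapted symplectic basis $v_-,v_+$ with positions $-a$ and $a$, where $0<a<m/2$. The operator $V$ maps each of its lattices onto the next smaller one. Consider a point of $Z_0$, and write $\eta v_+=\sum x_ie_i$ and $\eta v_-=\sum y_je_j$ with $x_i,y_j\in k$. The conditions on $\eta V$ and $F\eta$ say that
\begin{equation}\label{support}
x_i\ne0\Rightarrow\theta_i>-a,\ \theta'_i>a;\qquad y_j\ne0\Rightarrow\theta_j>a-m,\ \theta'_j>-a.
\end{equation}
So the class of $\eta$ is determined by the $x_i$ with $i\in\cI$ and the $y_j$ with $j\in\cJ$, where
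$$\cI=\{i\mid-a<\theta_i<a<\theta'_i\},\qquad\cJ=\{j\mid a-m<\theta_j<-a<\theta'_j\}.$$
Put
$$\cI_0=\{i\in\cI\mid\theta_i<0,\ \theta'_i<m/2\},\qquad\cJ_0=\{j\in\cJ\mid\theta_j<-m/2,\ \theta'_j<0\}.$$

Since $u$ is symplectic,
$$B_{ij}-B_{ji}=\pm\sum_{r\in\ZZ}(x_{i+rn}\,y_{j-rn}-y_{i+rn}\,x_{j-rn}).$$
Let $i\in\cI_0$ and $j\in\cJ_0$. Then $\theta'_i+\theta_j<0$ and $\theta'_j+\theta_i<0$, so the left side vanishes by the condition on $FB$. On the right side, \eqref{support} gives $x_{i+rn}=y_{i+rn}=0$ for $r<0$, $y_{j-rn}=0$ for $r>0$, and $x_{j-rn}=0$ for $r\ge0$. Hence $x_iy_j=0$.

It follows that $x$ vanishes on $\cI_0$ or $y$ vanishes on $\cJ_0$. The shift, together with multiplication of the form by $t$, exchanges the roles of $(\cI,\cI_0)$ and $(\cJ,\cJ_0)$. So we may assume $|\cI_0|\le|\cJ_0|$. As in Proposition \ref{fiber}, we obtain
$$\dim Z\le|\cI\setminus\cI_0|+|\cJ|+\lk^+(\Lambda).$$

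An arc in $\cI\setminus\cI_0$ either starts in $(0,a)$ or crosses both $0$ and $m/2$. The odd fixed links correspond to the arcs with $\theta_i<m/2$ and $\theta_i+\theta'_i>m$. Such an arc either starts in $(a,m/2)$, or satisfies $\theta_i<a$ and $\theta'_i>m-a$. The arcs of the first kind and the arcs in $\cI\setminus\cI_0$ together number at most $\kappa(\Lambda)$. An arc of the second kind, translated by $-m$, passes over $-a$ and is not in $\cJ$. By (A2), these arcs and the arcs in $\cJ$ together number at most $\deg P$.
\end{proof}

\subsection{Chains stable under $F$ alone}
The next bound is a Frobenius-twisted form of the dimension formula for affine Springer fibers \cite{KL,Be}. The count in the simple case is modeled on \cite{LS} and on the semimodules of \cite{dJO}.

\begin{prop}\label{onesided}
Let $P$ have positive slopes, and let $S$ be a family of strict chains in $P$ with constant $n_\theta$. Then
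$$\dim S+\sum_{\theta\bmod m}\binom{n_\theta}2\le\delta(P).$$
\end{prop}

\begin{proof}
Every complete refinement of a strict chain is $F$-stable. So it is enough to show that the complete $F$-stable chains form a space of dimension at most $\delta(P)$.

Write $P=P_1\oplus P_2$ with $P_1$ simple of smallest slope. Apply the proofs of Lemma \ref{contraction} and Proposition \ref{fiber} with $Q=0$, using only $F$. They show that the $F$-stable chains with given graded pieces have dimension at most
$$\rk P_2\cdot\deg P_1=\delta(P)-\delta(P_1)-\delta(P_2).$$
Hence we may assume that $P$ is simple, of rank $n$ and degree $d$. Then $\delta(P)=(n-1)(d-1)/2$.

Choose vectors $f_l$, $l\in\ZZ$, such that $f_1,\dots,f_n$ is a basis, $tf_l=f_{l+n}$ and $Ff_l=f_{l+d}$. Filter $P$ by the index $l$, and fix an orbit of the Iwahori subgroup stabilizing this filtration. Passing to leading terms sends every chain $\Lambda$ in the orbit to one monomial chain. Let $\theta(l)$ be the position of $f_l$ in it. If $\Lambda$ is $F$-stable, then $\theta(l+d)>\theta(l)$.

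Frobenius has zero differential. So the tangent space at $\Lambda$ to the $F$-stable locus in the orbit consists of the filtration-preserving endomorphisms $\xi$ with $\xi F\Lambda_j\subset\Lambda_j$ for all $j$, modulo those which preserve $\Lambda$. Taking leading terms, its dimension is at most the number of pairs $(l,l')$, modulo simultaneous translation by $n$, with
$$l\le l',\qquad\theta(l-d)\le\theta(l')<\theta(l).$$
For such a pair, $l'-l\equiv r\pmod d$ with $0<r<d$. The index $l$ is determined by $l'$ and $r$, and $\theta(l'-r)\ge\theta(l)>\theta(l')$. So the number of pairs is at most $\sum_{0<r<d}|S_r|$, where
$$S_r=\{l\in\ZZ/n\mid\theta(l+r)<\theta(l)\}.$$

It remains to show that $|S_r|+|S_{d-r}|\le n-1$. The sets $S_r+r$ and $S_{d-r}$ are disjoint, and so are $S_{d-r}+(d-r)$ and $S_r$. If $|S_r|+|S_{d-r}|=n$, it follows that $S_r+d=S_r$. Since $d$ is prime to $n$, one of $S_r$, $S_{d-r}$ is then all of $\ZZ/n$. This contradicts $\theta(l)\to\infty$.
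\end{proof}

\section{On reduced chains}\label{redsec}

We work in one of two settings.
\begin{itemize}
\item[(a)] We consider pairs $(\Lambda,\Lambda')$ of strict chains in $P$ and $P'$. The \emph{cuts} are the vertices in $m\ZZ$.
\item[(b)] We consider one strict chain $\Lambda=\Lambda'$ in $P=P'$, and $m$ is even. The \emph{cuts} are the vertices in $(m/2)\ZZ$.
\end{itemize}
The pair, or the chain, is \emph{reduced} if the span of every nontrivial link contains a cut.

\begin{prop}\label{key}
Let $P$ and $P'$ have positive slopes.
\begin{enumerate}
\item[(a)] Let $S$ be a nonempty family of pairs of strict chains with constant arcs. There is a reduced pair $(\Gamma,\Gamma')$, which agrees at the cuts with a member of $S$, such that for $(\Lambda,\Lambda')\in S$
$$\dim S+\lk(\Lambda,\Lambda')\le\delta(P)+\delta(P')+\lk(\Gamma,\Gamma').$$
\item[(b)] Let $S$ be a nonempty family of strict chains with constant arcs, and fix a sign. There is a reduced chain $\Gamma$, which agrees at the cuts with a member of $S$, such that for $\Lambda\in S$
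$$\dim S+\lk^\pm(\Lambda)\le\delta(P)+\lk^\pm(\Gamma).$$
\end{enumerate}
\end{prop}

The chains $\Gamma$ and $\Gamma'$ need not be complete, and they need not be $V$-stable away from the cuts.

\begin{proof}
We first prove (a).

\smallskip
\noindent{\bf Step 1: an auxiliary space.}
Put $Q=P'^\vee$. A chain $M$ in $P\oplus Q$ induces a chain $\Gamma$ in the subspace $P$ and a chain $\Gamma'^\vee$ in the quotient $Q$. Let $\mathcal M$ be the set of chains $M$ which are raised by $F_P$ and $V_Q$, and for which $(\Gamma,\Gamma')$ agrees at the cuts with a member of $S$.

The chains over a given strict pair $(\Gamma,\Gamma')$ have the form $(1+B)(\Gamma\oplus\Gamma'^\vee)$. Such a chain is raised by $F_P$ and $V_Q$ if and only if $FB$ and $BV$ raise the chains. By Lemma \ref{matrix}, these chains form an affine space whose dimension is the number of nontrivial links. In particular $\mathcal M$ is a family. Put
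$$\Phi(M)=\sum_{\theta\bmod m}\binom{n_\theta(M)}2.$$
We have $n_\theta(M)=n_\theta(\Gamma)+n_{-\theta}(\Gamma')$, and there are $\sum n_\theta(\Gamma)n_{-\theta}(\Gamma')$ trivial links. Hence
\begin{equation}\label{value}
\dim(\text{fiber})+\Phi(M)=\sum_\theta\binom{n_\theta(\Gamma)}2+\sum_\theta\binom{n_\theta(\Gamma')}2+\lk(\Gamma,\Gamma').
\end{equation}

Consider the irreducible subvarieties $W\subset\mathcal M$ on which the $n_\theta$ are constant. Choose one which maximizes $\dim W+\Phi$ and, subject to this, maximizes $\Phi$. We may replace $W$ by a dense open subset, so we assume that the arcs of $\Gamma$ and $\Gamma'$ are constant on $W$. Apply \eqref{value} to the preimage of $S$, and then to $W$. With Proposition \ref{onesided} this gives
$$\dim S+\lk(\Lambda,\Lambda')\le\dim W+\Phi\le\delta(P)+\delta(P')+\lk(\Gamma,\Gamma').$$
It remains to show that $(\Gamma,\Gamma')$ is reduced.

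\smallskip
\noindent{\bf Step 2: two modifications.}
Let $a<a'$ be positions with no cut between them. For $M\in\mathcal M$ define $k$-vector spaces
\begin{align*}
T^+(M)&=\{v\in M_{\ge a}\mid F_Pv,\,V_Qv\in M_{>a'}\}\big/M_{\ge a'},\\
T^-(M)&=\big(M_{>a}\big/(M_{>a'}+F_PM_{\ge a}+V_QM_{\ge a})\big)^*.
\end{align*}
If $v\in T^+(M)$ does not lie in $M_{>a}$, define $M^+$ by $M^+_j=M_j+kv$ for $a<j<a'$. If $\psi\in T^-(M)$ does not vanish on $M_{\ge a'}$, define $M^-$ by $M^-_j=M_j\cap\ker\psi$ for $a<j<a'$. In both cases we extend periodically and keep the other lattices. These are chains of $\cO$-lattices, because $tM_{\ge a}\subset M_{>a'}$.

The following facts are immediate from the definitions.
\begin{itemize}
\item The chains $M^\pm$ lie in $\mathcal M$, and distinct lines in $T^\pm(M)$ give distinct chains.
\item The pair $(n_a,n_{a'})$ becomes $(n_a\mp1,n_{a'}\pm1)$, and the other $n_\theta$ are unchanged. Hence $\Phi(M^+)+\Phi(M^-)=2\Phi(M)+2$.
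\item The chain $M$ is obtained from $M^\pm$ by a modification of the opposite sign.
\item We have $\dim T^\mp(M^\pm)=\dim T^\mp(M)+1$.
\end{itemize}

Suppose that both modifications exist at every point of $W$. Let $\tau^\pm$ be the generic dimension of $T^\pm(M)$, and restrict to the open set where these values are taken. The pairs $(M,M^\pm)$ form a family of dimension $\dim W+\tau^\pm-1$. Its fibers over $M^\pm$ have dimension at most $\tau^\mp$. So the chains $M^\pm$ include an irreducible subvariety $W^\pm\subset\mathcal M$ with
$$\dim W^\pm\ge\dim W+\tau^\pm-\tau^\mp-1.$$
Adding the two inequalities gives
$$\big(\dim W^++\Phi(M^+)\big)+\big(\dim W^-+\Phi(M^-)\big)\ge2\big(\dim W+\Phi(M)\big).$$
Thus both $W^+$ and $W^-$ maximize $\dim+\Phi$, and one of them has a larger value of $\Phi$ than $W$. This contradicts the choice of $W$.

\smallskip
\noindent{\bf Step 3: a link gives both modifications.}
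Suppose that $(i,j)$ is a nontrivial link of $(\Gamma,\Gamma')$ whose span $[a,a']=[\theta_i,-\varphi_j]$ contains no cut. The vector $v=e_i\in P$ has position $a$. It satisfies $V_Qv=0$, and $F_Pv$ has position $\theta'_i>a'$. So $v$ defines a chain $M^+$.

For $(x,y)\in P\oplus Q$ let $\psi(x,y)$ be the constant term of $\langle e'_j,y\rangle$. This functional vanishes on $M_{>a'}$ and on the image of $F_P$, but not on $M_{\ge a'}$. It vanishes on $V_QM_{\ge a}$, since $\sigma\langle e'_j,Vy\rangle=\langle Fe'_j,y\rangle$ and $a+\varphi'_j>0$. So $\psi$ defines a chain $M^-$. By Step 2 there is no such link, and (a) is proved.

\smallskip
\noindent{\bf Step 4: proof of (b).}
Take $Q=P^\vee$, but let $t$ act on $Q$ by $\pm t$, according to the chosen sign. This changes neither the lattices in $Q$ nor the operator $V$. Let $\omega\big((x,y),(x',y')\big)$ be the constant term of $\langle x,y'\rangle-\langle x',y\rangle$. This is an alternating $k$-bilinear form on $P\oplus Q$. The adjoint of $t$ is $\pm t$, and $F_P$ and $V_Q$ are adjoint up to $\sigma$.

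Define $\mathcal M$ as before, with the additional condition $M_{-j}=M_j^\perp$. The matrix of a linear map $B$ now satisfies $B_{i+n,j-n}=\pm B_{ij}$. Normalize $B$ to be supported where $\theta_i+\theta_j<0$. Then $(1+B)(\Gamma\oplus\Gamma^\vee)$ is self-dual if and only if $B_{ij}=B_{ji}$. For the minus sign, this forces the entries at odd fixed links to vanish. So, with
$$\Phi(M)=\sum_{0<\theta<m/2}\binom{n_\theta(M)}2,$$
formula \eqref{value} becomes
$$\dim(\text{fiber})+\Phi(M)=\sum_{\theta\bmod m}\binom{n_\theta(\Gamma)}2+\lk^\pm(\Gamma).$$

A member of $\mathcal M$ is determined by $M_0\supset\dots\supset M_{m/2}$. By adjointness, the raising conditions need only be checked in this range. So Step 2 applies for $0<a<a'<m/2$, with the modifications extended by duality. A span without a cut can be moved into $(0,m/2)$ by a translation and the involution. So Step 3 applies as well.
\end{proof}

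\section{On the number of links}

\subsection{}
Regard the arcs of a strict chain, modulo $m$, as the edges of a directed graph on the positions modulo $m$. By (A1), the edges can be partitioned into simple cycles; loops are allowed. Fix such a partition.

Let $n_\gamma$ be the number of edges of a cycle $\gamma$, and let $d_\gamma m$ be their total length. Then $d_\gamma\ge1$, and each vertex is crossed by exactly $d_\gamma$ arcs of $\gamma$. At most one arc of $\gamma$ starts at any given position. We have $\sum n_\gamma=\rk P$ and $\sum d_\gamma=\deg P$.

Let $\iota\in\{1,2\}$ be the number of cuts modulo $m$, and put $x_\gamma=n_\gamma-\iota d_\gamma$.

\begin{lemma}\label{cycles}
For a reduced pair, or a reduced chain, the number of links $(i,j)$ with $i$ in $\gamma$ and $j$ in $\gamma'$ is at most
$$\iota\, d_\gamma d_{\gamma'}+\min(x_\gamma,x_{\gamma'}).$$
\end{lemma}

\begin{proof}
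Fix $i$. The arc $j$ crosses the vertex $-\theta_i+\frac12$, so there are at most $d_{\gamma'}$ choices for $j$. If the arc $i$ crosses no cut, the link is trivial. Then $j$ starts at $-\theta_i$, and there is at most one choice. At most $\iota d_\gamma$ edges of $\gamma$ cross a cut. So the number of links is at most
$$n_\gamma+\iota d_\gamma(d_{\gamma'}-1)=\iota\, d_\gamma d_{\gamma'}+x_\gamma.$$
Now exchange $\gamma$ and $\gamma'$.
\end{proof}

\begin{lemma}\label{oddcycle}
In setting \textup{(b)}, let $\Gamma$ be reduced and $V$-stable at the cuts. Let $\lk^-_\gamma$ and $\kappa_\gamma$ be the contributions to $\lk^-(\Gamma)$ and $\kappa(\Gamma)$ of the links and arcs within one cycle $\gamma$. Then
$$\lk^-_\gamma+\kappa_\gamma\le d_\gamma^2+d_\gamma+x_\gamma+\begin{cases}1&\text{if }x_\gamma<0,\\0&\text{if }x_\gamma\ge0.\end{cases}$$
\end{lemma}

\begin{proof}
All arcs in this proof belong to $\gamma$, and we drop the subscript from $n_\gamma,d_\gamma,x_\gamma$. Represent each edge by an arc starting in $(-m/2,m/2)$, and call it positive or negative according to the sign of its starting point. Let $p$ be the number of positive arcs. Let $l$ be the number of arcs crossing both $0$ and $m/2$; these are negative by (A3). Thus $\kappa_\gamma=p+l$. Let $y$ be the number of negative arcs crossing $0$. We count the orbits of links in three groups.

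\smallskip
\noindent(1) \emph{Both arcs are positive.} If $\theta_i\in(0,m/2)$, then $\theta'_i<3m/2$ by (A3), and so $-\theta_j\in(m/2,m)$. Hence the link is determined by its two edges, and both of them cross $m/2$. If the edges coincide, the link is an odd fixed link and is not counted. There are $d-l$ positive arcs crossing $m/2$. This group has at most $\binom{d-l}2$ orbits.

\smallskip
\noindent(2) \emph{One arc is negative and does not cross $0$.} Such an arc lies in at most one link. This group has at most $n-p-y$ orbits.

\smallskip
\noindent(3) \emph{One arc $i$ is negative and crosses $0$.} For a link $(i,j)$ we have $\theta_j\le-\theta_i<\theta'_j$. If $\theta_j<0$, then $j$ crosses $0$, and we record the multiset $\{i,j\}$. If $\theta_j>0$, the span lies in $(-m/2,0)$, so the link is trivial and $\gamma$ visits the position $-\theta_i$. In this case we record $\{i,j_0\}$, where $j_0$ is the arc crossing $0$ which ends first. Following $\gamma$ backwards from $-\theta_i$ shows that $\theta'_{j_0}\le-\theta_i$, so $(i,j_0)$ is not a link. Therefore different orbits are recorded by different multisets. Each multiset consists of two arcs crossing $0$, at least one of which starts in $(-m/2,0)$. This group has at most
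$$\binom{d+1}2-\binom{d-y+1}2\le\binom d2+y$$
orbits.

\smallskip
If $l<d$, then $\binom{d-l}2+l\le\binom d2$. Adding up gives
$$\lk^-_\gamma+\kappa_\gamma\le d(d-1)+n=d^2+d+x.$$
If $l=d$, then $\gamma$ has no position in $(0,m/2)$. So $p=0$ and there are no trivial links. Only group (3) remains, and $\lk^-_\gamma+\kappa_\gamma\le\binom d2+2d$. This is at most $d(d-1)+n$ if $x\ge0$. It is always at most $d(d-1)+n+1$, since $n\ge l=d$.
\end{proof}

\subsection{}
Call $P$ \emph{narrow} if its slopes lie in $[\frac1{r+1},\frac1r]$ for some $r\ge2$. Then $P^+=\bigoplus_{i=1}^dE_{1/h_i}$, where $d=\deg P$, and the $h_i$ are the integers which differ by at most one and have sum $\rk P$. We define $d'$ and $h'_j$ for $P'$ in the same way.

\begin{prop}\label{count}
Let $P$ and $P'$ be narrow. Let $(\Gamma,\Gamma')$, resp.\ $\Gamma$, be reduced and $V$-stable at the cuts.
\begin{enumerate}
\item[(1)] In setting \textup{(a)}, $\ \lk(\Gamma,\Gamma')\le\sum_{i,j}\min(h_i,h'_j)$.
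\item[(2)] In setting \textup{(b)}, $\ \lk^+(\Gamma)\le\sum_{i<j}\min(h_i,h_j)+\sum_i(\lfloor h_i/2\rfloor+1)$.
\item[(3)] In setting \textup{(b)}, if all $h_i\in\{2,3\}$, then
$$\deg P+\kappa(\Gamma)+\lk^-(\Gamma)\le\sum_{i<j}\min(h_i,h_j)+\sum_i(h_i+1).$$
\end{enumerate}
\end{prop}

\begin{proof}
To \emph{balance} a list of integers is to replace two entries $x,x'$ with $x+2\le x'$ by $x+1,x'-1$. By concavity, this does not decrease $\sum_\gamma\min(x_\gamma,z)$ for any $z$. It increases $\Sigma=\sum_{\gamma<\gamma'}\min(x_\gamma,x_{\gamma'})$ by at least one. Note that $\Gamma$ has at most $d$ cycles.

\smallskip
(1) By (A3) no arc crosses two cuts, so all $x_\gamma\ge0$. Lemma \ref{cycles} gives $\lk\le dd'+\sum\min(x_\gamma,x_{\gamma'})$. Extend the two lists by zeros to lengths $d$ and $d'$, and balance each as long as possible. We arrive at the lists $(h_i-1)$ and $(h'_j-1)$, and (1) follows.

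\smallskip
(2) A cycle $\gamma$ has at most $2d_\gamma$ fixed links, since the arc of a fixed link crosses the cut at the center of its span. By Lemma \ref{cycles}, the links within $\gamma$ form at most $d_\gamma^2+d_\gamma+\lfloor x_\gamma/2\rfloor$ orbits. Hence
$$\lk^+\le d^2+d+\Sigma+\sum_\gamma\lfloor x_\gamma/2\rfloor.$$
Balancing lowers the last sum by at most one, so it does not lower the right side. Since $\sum x_\gamma=\rk P-2d\ge0$, we can balance until no entry is negative. Then we extend the list by zeros to length $d$ and balance again. We arrive at the list $(h_i-2)$, and (2) follows.

\smallskip
(3) Put $x=\sum x_\gamma$, which is the number of $i$ with $h_i=3$. Let $z$ be the number of negative $x_\gamma$. Lemmas \ref{cycles} and \ref{oddcycle} give
$$\lk^-+\kappa\le d^2+d+x+\Sigma+z.$$
Balancing a negative entry against a positive one does not lower $\Sigma+z$. When no entry is negative, $\Sigma\le\sum_{\gamma<\gamma'}x_\gamma x_{\gamma'}\le\binom x2$. So
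$$d+\kappa+\lk^-\le\Big(d(d-1)+\binom x2\Big)+(3d+x),$$
which is (3).
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The upper bound}
First let $P$ and $Q$ be the parts of $N$ of slope $0$ and $1$, and let $N_0$ be the rest. The stable chains in $P$ and $Q$ form discrete sets and have no links. So $\dim\cX(N)\le\dim\cX(N_0)$ by Proposition \ref{fiber}. Direct sum with a fixed chain gives the reverse inequality. Since $D$ and $\Delta$ are the same for $N$ and $N_0$, we assume for the rest of this section that the slopes $0$ and $1$ do not occur.

We prove $\dim\cX(N)\le D(N)+\Delta(N)$ by induction on the rank. Let $r\ge2$ be maximal such that some slope $\lambda$ satisfies $\min(\lambda,1-\lambda)\le1/r$.

\smallskip
\noindent{\bf The linear case.} Let $P$ be the part of $N$ with slopes $\le1/r$. Let $Q$ be the part with slopes $\ge1-1/r$ and $>1/2$, and let $N_0$ be the rest. Then $P$ and $P'$ are narrow. The slopes of $P,N_0,Q$ are in increasing order, and this remains weakly true for their hulls. Hence $\Delta(N)=\Delta(P)+\Delta(N_0)+\Delta(P')$.

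Divide any family in $\cX(N)$ according to the arcs of $\Lambda$ and $\Lambda'$. Propositions \ref{fiber}, \ref{key}(a) and \ref{count}(1) give
$$\dim\cX(N)\le\dim\cX(N_0)+\rk N_0\cdot(d+d')+\delta(P)+\delta(P')+\sum_{i,j}\min(h_i,h'_j).$$
The simple summands of $N_0^+$ have rank $\le r$, while all $h_i$ and $h'_j$ are $\ge r$. So $\rk N_0\cdot(d+d')$ is the contribution to $D(N)$ of the pairs of summands with exactly one member in $N_0^+$. By \eqref{delta} and induction, the right side is at most $D(N)+\Delta(N)$.

\smallskip
\noindent{\bf The symplectic case.} If $r\ge3$, let $P$ be the part with slopes $\le1/r$. If $r=2$, let $P$ be a maximal isotropic subisocrystal with slopes $\le1/2$. Choose $N=P\oplus N_0\oplus Q$ as in \S\ref{contr}. For $r=2$ we have $N_0=E_{1/2}^{\,\epsilon}$. Again $P$ is narrow, and $\Delta(N)=\Delta(P)+\Delta(N_0)$ by \eqref{rhosp}.

Suppose that $r\ge3$ or $\epsilon=0$. Propositions \ref{fiber}, \ref{key}(b) and \ref{count}(2), with \eqref{delta}, give
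$$\dim\cX(N)\le\dim\cX(N_0)+\Delta(P)+\rk N_0\cdot d+2\sum_{i<j}\min(h_i,h_j)+\sum_i\big(\lfloor h_i/2\rfloor+1\big),$$
where the $h_i$ are those of $P$. The last three terms add up to $D(N)-D(N_0)$, so induction applies.

Suppose that $r=2$ and $\epsilon=1$. Then $\dim\cX(N_0)=0$. We use Proposition \ref{oddfiber}, Proposition \ref{key}(b) with the minus sign, and Proposition \ref{count}(3). Here $\kappa(\Gamma)=\kappa(\Lambda)$, because $\kappa$ depends only on the lattices at the cuts. We obtain
$$\dim\cX(N)\le\Delta(P)+2\sum_{i<j}\min(h_i,h_j)+\sum_i(h_i+1).$$
As all $h_i\in\{2,3\}$, this equals $D(N)+\Delta(N)$.

\subsection{Two lemmas for the lower bound}\label{lower}
Let $I$ be the Iwahori subgroup. The \emph{generic class} of $w$ is the largest $\sigma$-conjugacy class which meets $IwI$.

\begin{lemma}\label{purity}
If $w\in\Adm(\mu)$ has generic class $b^+$, then
$$\dim X(\mu,b)\ge\ell(w)-\langle2\rho,\nu_{b^+}\rangle+\Delta(b).$$
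\end{lemma}

\begin{proof}
We use three known results.
\begin{itemize}
\item Every class below a class meeting $IwI$ meets $\overline{IwI}$ \cite[Thm.~2.1, Cor.~2.8, Thm.~3.1]{He2}.
\item On an irreducible variety mapping to the loop group, the locus where the Newton point is not generic is empty or pure of codimension one \cite[Thm.~1]{Vi2}.
\item If $b$ meets $Iw'I$, then
$$\dim X_{w'}(b)=\ell(w')-\langle2\rho,\nu_b\rangle-{\rm codim}\big([b]\cap Iw'I,\ Iw'I\big);$$
see \cite[Cor.~3.12]{MV}. Codimensions are taken modulo a small congruence subgroup.
\end{itemize}
By the first result, the stratum of $b$ in $\overline{IwI}$ has an irreducible component $C$. Applying the second one repeatedly, we descend from $\overline{IwI}$ to $\overline C$ through irreducible closed subsets. At each step the dimension drops by one and the generic class drops strictly. So $C$ has codimension at most $\lgt[b,b^+]$. Its generic point lies in $Iw'I$ for some $w'\le w$, and $w'$ is admissible. The third result gives
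$$\dim X_{w'}(b)\ge\ell(w)-\langle2\rho,\nu_b\rangle-\lgt[b,b^+].$$
Now use \eqref{length}.
\end{proof}

It remains to find $w\in\Adm(\mu)$ with generic class $b^+$ and
\begin{equation}\label{goal}
\ell(w)-\langle2\rho,\nu_{b^+}\rangle\ge D(b).
\end{equation}
For a class $b'$ with slopes $\lambda_i$, put $H_r(b')=\sum_i\min(1,r\lambda_i)$.

\begin{lemma}\label{vertices}
Consider an $F$-stable chain in the isocrystal of $b'$, and a set of at most $r$ vertices modulo $m$. The number of arcs modulo $m$ which cross one of these vertices is at most $H_r(b')$.
\end{lemma}

\begin{proof}
The lattices at the given vertices form a coarser chain. The number in question is the dimension of the kernel of $F$ on the sum of its graded pieces over one period. This dimension is subadditive in exact sequences of isocrystals. For a simple isocrystal it is at most the rank, and it is at most $r$ times the degree by (A2).
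\end{proof}

Let $\beta(x)$ be the sum of the $x$ smallest slopes of $b'$. Then $H_r(b')=\min_x(n-x+r\beta(x))$, where $n$ is the rank. So $H_r(b')\ge H_r(b^+)$ says that the polygon $\beta$ lies above the supporting line of slope $1/r$ of the polygon of $b^+$. Every side of the latter polygon has slope $1/r$ or $1-1/r$ for some $r\ge2$. This gives the following criterion.
\begin{itemize}
\item[$(*)$] If $H_r(b')\ge H_r(b^+)$ for all $r\ge2$, and the same holds for the duals, then $b'\le b^+$.
\end{itemize}

\subsection{The lower bound in the linear case}
Let $m=\max h_i$. In the $i$-th simple summand of $N^+$, put $A=F$ if the slope is $\le1/2$, and $A=V$ otherwise. Choose a basis $f_1,\dots,f_{h_i}$ of this summand with $Af_l=f_{l+1}$ and $Af_{h_i}=tf_1$. Give $f_l$ the position $l-\frac12$. This defines a chain of period $m$ in $N^+$, which is raised by $F$ and by $V$.

All complete refinements of this chain lie in $\cX(N^+)$. They form a variety of dimension $\sum_\theta\binom{n_\theta}2=D(b)$. A dense open subset of it lies in $X_w(b^+)$ for some $w\in\Adm(\mu)$. The dimension formula quoted in the proof of Lemma \ref{purity} then gives \eqref{goal}.

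For $r\ge2$ consider the vertices $1,\dots,\min(r,m)$. In the $i$-th summand, they are crossed by $\min(h_i,r)$ of the arcs of $A$ and by all $h_i$ arcs of $tA^{-1}$. So they are crossed by $H_r(b^+)$ arcs of $F$ in total. This number depends only on $w$. By Lemma \ref{vertices}, every class $b'$ meeting $IwI$ satisfies $H_r(b')\ge H_r(b^+)$. The same argument for $V$ treats the duals. By $(*)$, the generic class of $w$ is $b^+$.

\subsection{The lower bound in the symplectic case}\label{lowersp}
Put $m=2g$, and place the positions modulo $m$ on a circle. The vertices are the gaps between them. Take a noncrossing perfect matching of these points which is invariant under the reflection $\theta\mapsto-\theta$. Let $w(\theta)$ be the first position after $\theta$ which is congruent to the partner of $\theta$. Then
$$w(-\theta)=m-w(\theta),\qquad\theta<w(\theta)<\theta+m,$$
so $w\in\Adm(\mu)$ by \cite{KR}. Each chord gives two arcs, one along each of its sides.

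The length of $w$ is the number of inversions of this affine permutation, counted modulo translation by $m$ and the reflection. An inversion is a pair of nested arcs. Any two chords give two inversions, so there are $g(g-1)$ modulo translation. Such an inversion is fixed by the reflection exactly when its two chords are mirror images. If $s$ chords are their own mirror images, then $g-s$ inversions are fixed. Hence
\begin{equation}\label{matching}
\ell(w)=(g^2-s)/2.
\end{equation}
For $s\le1$ this is the maximal length in $p$-rank zero, found in \cite[\S8]{GY}.

\smallskip
\noindent{\bf The matching.} Call a gap a \emph{tip} if its two neighboring points are matched. To \emph{insert a layer of size $h$} is to insert $h$ new pairs of matched neighbors, symmetrically, with at least one pair in each tip. The new matching has exactly $h$ tips. We require that one of the new chords is its own mirror image if $h$ is odd, and that none is if $h$ is even.

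If $\epsilon=0$, start with the empty matching, and insert layers of sizes $h_i$ in increasing order. If $\epsilon=1$, start with $2\,\#\{i\mid h_i=2\}+1$ parallel chords of the form $\{\theta,-\theta\}$, and insert layers of sizes $h_i\ge3$ in increasing order.

This is always possible. A tip on the axis can be filled by one symmetric pair or by two mirror-image pairs. So after a layer of size $h'$, a layer of size $h\geq h'$ needs only $h'$ pairs if $h\equiv h'\pmod2$, and $h'+1$ pairs otherwise. After the initial chords, it needs three pairs if $h$ is odd and four if $h$ is even. The remaining pairs are inserted two at a time. The final matching has $g$ chords and $s=s(b)$.

\smallskip
\noindent{\bf Every class meeting $IwI$ is $\le b^+$.} Fix $r\ge2$. At each stage we mark $r$ tips, or all tips if there are fewer. When a layer of size $h$ is inserted, we move each mark to a new tip inside its old gap. Then we mark further new tips until there are $\min(h,r)$ marks. In the end at least $\epsilon+\sum_i\min(h_i,r)$ chords have marks on both sides. Both arcs of such a chord cross a marked vertex, and one arc of every other chord does. So at least
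$$g+\epsilon+\sum_i\min(h_i,r)=H_r(b^+)$$
arcs cross a marked vertex. The claim follows from Lemma \ref{vertices} and $(*)$.

\smallskip
\noindent{\bf Some class meeting $IwI$ is $\ge b^+$.} The standard symplectic space is the orthogonal sum of subspaces indexed by the layers and by the set of initial chords. This decomposition is stable under $w$.

Consider a layer of size $h\ge3$. Number its basis vectors $e_l$ consecutively, so that $e_{l+2h}=te_l$ and $2l-1$ is matched with $2l$. The pairs $(2l,2l+1)$ are permuted by the reflection. So, with suitable signs, $e_{2l}\mapsto e_{2l}\pm e_{2l+1}$ and $e_{2l+1}\mapsto e_{2l+1}$ define an element of $I$. Let $u$ be the product of these elements over all such layers. Put $F=\dot wu\sigma$, where $\dot w$ is a signed monomial representative of $w$. On the given layer,
$$Fe_{2l}=\pm e_{2l+2}\pm e_{2l-1+2h},\qquad Fe_{2l+1}=\pm e_{2l+2}.$$
Let $\Gamma_l$ be the lattice spanned by the $e_{l'}$ with $l'\ge2l$. Then $F\Gamma_l\subset\Gamma_{l+1}$ and $t^{-1}F^he_0\equiv\pm e_0\pmod{\Gamma_1}$. So the slope $1/h$ occurs. By duality, the isocrystal of this layer is $E_{1/h}\oplus E_{1-1/h}$.

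The remaining summands form a symplectic isocrystal whose rank is that of the slope $1/2$ part of $b^+$. Its class is at least the supersingular one. So the class of $F$ is $\ge b^+$.

\smallskip
Thus $w$ has generic class $b^+$. By \eqref{rhosp},
\begin{equation}\label{leaf}
\langle2\rho,\nu_{b^+}\rangle=\frac{g(g+1)}2-\sum_i(h_i+1)-2\sum_{i<j}\min(h_i,h_j)-\epsilon(2c+1).
\end{equation}
Since $g=\epsilon+\sum h_i$, formulas \eqref{matching} and \eqref{leaf} give $\ell(w)-\langle2\rho,\nu_{b^+}\rangle=D(b)$. This proves \eqref{goal} and completes the proof of Theorem \ref{main}. \qed

\section{Newton strata of Shimura varieties}

\subsection{The product structure}
At hyperspecial level, the Newton stratum of every $b\in B(G,\mu)$ is nonempty \cite{VW}. It admits finite surjections from products of an Igusa variety and a truncated Rapoport--Zink space. These surjections respect the $p$-divisible groups up to a Frobenius twist \cite{Oo,Ma}. The Igusa variety has dimension $\langle2\rho,\nu_b\rangle$ \cite{Ha2}.

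An Iwahori level structure is a flag of subgroups of the $p$-torsion, so the product structure pulls back to Iwahori level. By Dieudonn\'e theory, the perfection of the reduced Rapoport--Zink space with Iwahori level is $X(\mu,b)$; one applies \cite[\S3]{Zh} to each member of the chain. Hence the Newton stratum at Iwahori level has dimension $\dim X(\mu,b)+\langle2\rho,\nu_b\rangle$. By Theorem \ref{main} and \eqref{length}, this equals
\begin{equation}\label{stratum}
D(b)+\langle2\rho,\nu_{b^+}\rangle-\lgt[b,b^+].
\end{equation}

\subsection{Proof of Theorem \ref{siegel}}
Formula \eqref{leaf} holds for every $p$-rank, now with $g=f+\epsilon+\sum h_i$. It gives
$$D(b)+\langle2\rho,\nu_{b^+}\rangle=\frac{g(g+1)}2-\frac{g-f+s(b)}2.$$
Substitute this in \eqref{stratum}. \qed

\subsection{Proof of Theorem \ref{unitary}}
The special fiber has dimension $d(n-d)$. For the slopes $\lambda_i$ of $b^+$,
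$$d(n-d)-\langle2\rho,\nu_{b^+}\rangle=\sum_{i,j}\min\big(\lambda_i(1-\lambda_j),\,\lambda_j(1-\lambda_i)\big).$$
The slopes $0$ and $1$ contribute nothing. An ordered pair of other simple summands, of ranks $h$ and $h'$, contributes $\min(h,h')-1$ if their slopes lie on the same side of $1/2$, and $1$ otherwise. So the sum equals $c^2+\sum_{r\ge2}(a_r^2+a_r'^2)$. On the other hand,
$$2D(b)+n_0=\sum_{i,j}\min(h_i,h_j)=2c^2+\sum_{r\ge2}(a_r+a'_r)^2.$$
Subtracting \eqref{stratum} from $d(n-d)$ gives the result. \qed

\end{document}
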